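\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Corollary C}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Convex differentiation bases]{Convex differentiation bases \\ vs Kakeya trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a family $\B$ of convex bodies in $\R^n$ which is invariant under translations and dilations, we determine when integrals can be differentiated along $\B$. Our main result shows that $\B$ has the density property iff it avoids certain explicit configurations, which we call Kakeya trees. In that case its maximal operator is $L_p$-bounded for every $p>1$, and $\B$ differentiates $L\log^kL$ for some $k$. The obstruction is not two-dimensional: we find directions in $\R^3$ with an unbounded maximal operator and no Kakeya shadows, which solves a problem of Parcet and Rogers. We also classify the linear groups whose orbits are density bases, and show that the dichotomy fails without dilation invariance.
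\end{abstract}

\maketitle

\section*{Introduction}

Given a family $\B$ of nonempty bounded open sets in $\R^n$, the differentiation problem asks which locally integrable functions satisfy
$$\lim_{\substack{x\in B\in\B\\ \operatorname{diam}B\to0}}\frac1{|B|}\int_Bf\,=\,f(x)\qquad\text{for a.e. }x.$$
We say that $\B$ differentiates such functions, and that $\B$ is a \emph{density basis} if it differentiates all characteristic functions. The problem is governed by the maximal operator $M_\B f(x)=\sup_{x\in B\in\B}|B|^{-1}\int_B|f|$. We call $\B$ a \emph{convex basis} when its members are convex and it is invariant under translations and dilations.

Three examples have been understood since the 1930s. Balls differentiate $L_1$, boxes parallel to the axes differentiate $L\log^{n-1}L$ \cite{JMZ}, and arbitrary rectangles are not even a density basis \cite{BF}. Between them lie the rectangles and tubes in lacunary directions, studied by Str\"omberg, C\'ordoba/Fefferman, Nagel/Stein/Wainger, Sj\"ogren/Sj\"olin and Carbery \cite{St,CF,NSW,SS,C}. This suggests the following questions.
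\begin{itemize}
\item[Q1)] Which convex bases are density bases? Must they differentiate $L_p$ for all $p>1$?
\item[Q2)] Can this be decided from two-dimensional projections?
\item[Q3)] Which groups of linear maps generate density bases?
\end{itemize}

Hagelstein/Stokolos \cite{HS1} proved that the maximal operator of a convex density basis is $L_p$-bounded for large $p$, depending on the basis. We know of no stronger general result for $n\ge3$. In the plane, Bateman \cite{B} characterized the good sets of directions by the splitting number of a tree, and Gauvan \cite{G} and Hagelstein/Stokolos \cite{HS2} carried his method over to convex bases. A gap affecting these papers was found by Hagelstein/Radillo-Murguia/Stokolos \cite{HRS}, who repaired the argument for separated directions. The planar directional problem has since been revisited by Kroc/Lee/Pramanik \cite{KLP}.

For directions in $\R^n$, Parcet/Rogers \cite{PR2} gave a sufficient condition, called HD-lacunarity in \cite{PR1}, and a necessary condition on the two-dimensional shadows. They left open whether boundedness depends on $p$. In \cite{PR1} they showed that infinite orbits of orthogonal groups have a shadow which supports Besicovitch's construction, and they used it to obstruct Fourier summability on $\R^n\rtimes\G$. We answer Q1--Q3 in all dimensions, without using the planar characterization.

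By a \emph{shape} we mean a compact convex set $E=-E\subset\R^n$ of any dimension. It is determined by the seminorm $|\xi|_E=\max_{x\in E}\langle\xi,x\rangle$. Let $\mu_E$ be the normalized Lebesgue measure of $E$ in its linear span. For a family $\E$ of shapes, set
$$M_\E f(x)=\sup_{E\in\E}\,\sup_{r>0}\int|f(x+ry)|\,d\mu_E(y).$$
We write $\|M_\E\|_p$ for its norm on $L_p(\R^n)$, understood as the supremum over finite subfamilies. Segments give directional maximal operators, and $k$-dimensional discs give maximal averages over $k$-planes. The shapes of a basis $\B$ are the sets $\overline{B-B}$ with $B\in\B$.

A \emph{Kakeya tree} in $\E$, of height $N$ and precision $\eps$, consists of shapes $E_\eta\in\E$ indexed by $\eta\in\{0,1\}^N$, a vector $t\in\R^n$, and a vector $\xi_u\in\R^n$ for each binary word $u$ of length less than $N$, such that
$$\big|\xi_{\eta_1\cdots\eta_{k-1}}-\eta_k\,t\big|_{E_\eta}\,<\,\eps\,|t|_{E_\eta}\qquad\text{for all $\eta$ and }1\le k\le N.$$
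In other words, the shapes below the left child of $u$ hardly distinguish $\xi_u$ from $0$, and those below the right child hardly distinguish it from $t$. We say that $\E$ \emph{admits Kakeya trees} if it contains one for every $N\ge1$ and every $\eps>0$.

\begin{TheoA}
The following properties of a convex basis $\B$ in $\R^n$ are equivalent:
\begin{itemize}
\item[i)] $\B$ is a density basis,
\item[ii)] $\B$ differentiates every function locally in $L\log^kL$, for some $k$,
\item[iii)] $M_\B$ is bounded on $L_p(\R^n)$ for every $p>1$,
\item[iv)] The shapes of $\B$ do not admit Kakeya trees.
\end{itemize}
Moreover, the following estimates hold for an arbitrary family $\E$ of shapes.
\begin{itemize}
\item[a)] If $\E$ has no Kakeya tree of height $N$ and precision $\eps$, then
$$\|M_\E\|_p\le\Big(\frac p{p-1}\Big)^{C(n,\eps)N^n}\qquad\text{for }1<p\le2.$$
\item[b)] If $\E$ has a Kakeya tree of height $N$ and precision $N^{-2}$, then
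$$\|M_\E\|_p\ge c_n(\log N)^{1/p}\qquad\text{for }1\le p<\infty.$$
\end{itemize}
\end{TheoA}

In particular, $M_\E$ is bounded either for all $1<p<\infty$ or for none.

The heart of the matter is a). Known positive results start from coordinates in which the family is lacunary, while here no coordinates are given. We construct them one vector at a time, by a Gram--Schmidt process which runs simultaneously for many seminorms. Different subfamilies may require different corrections of the new vector. Two incompatible corrections produce a branching of a Kakeya tree, so conflicts can occur only boundedly often. A localization principle modelled on \cite{NSW,PR2} then completes the argument. Estimate b) uses the percolation idea of Bateman/Katz \cite{BK} and Bateman \cite{B}, with periodic stripes in place of sticky maps.

We now turn to Q2. Given $\Omega\subset\mathbb S^{n-1}$, let $M_\Omega$ be the maximal operator of the segments $[-\omega,\omega]$ with $\omega\in\Omega$. The \emph{shadow} $\Omega_\Pi$ on a two-dimensional subspace $\Pi$ is the set of directions of the nonzero orthogonal projections of $\Omega$ onto $\Pi$. Following \cite{PR1}, $\Omega$ \emph{admits Kakeya shadows} if there is $c_0$ with the following property. For each $m\ge1$, some plane $\Pi$ contains a set $F$ and finitely many disjoint rectangles $R$, pointing in directions of $\Omega_\Pi$, such that
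$$|F|\le\frac{c_0}m\sum_R|R|\qquad\text{and}\qquad|R|\le c_0|(3R\setminus R)\cap F|.$$
Here $3R$ is obtained by tripling the length of $R$. Parcet and Rogers asked in \cite[Section 3.1]{PR1} whether a set without Kakeya shadows can fail to be HD-lacunary.

\begin{TheoB}
There is a sequence of directions $\Omega\subset\mathbb S^2$ such that, for every $1<p<\infty$,
$$\sup_\Pi\big\|M_{\Omega_\Pi}:L_p(\Pi)\to L_p(\Pi)\big\|<\infty\qquad\text{and}\qquad\|M_\Omega\|_p=\infty.$$
This set does not admit Kakeya shadows, and it is not a finite union of $\mathrm{HD}$-lacunary sets of finite order.
\end{TheoB}

It was suggested in \cite{PR2} that uniformly lacunary shadows should suffice for boundedness, and a characterization by lacunarity of projections is stated in the preprint \cite{KP}. Theorem B shows that uniform control of the shadows is not enough.

Our answer to Q3 is a counterpart, for general linear groups, of the rigidity of orthogonal orbits in \cite{PR1}. Call a linear group \emph{block conformal} if $\R^n$ is a direct sum of invariant subspaces, on each of which the group acts by similarities for some Euclidean norm.

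\begin{TheoC}
Let $\G\subset GL_n(\R)$ be any subgroup and let $B$ be a nonempty bounded open convex set. The convex basis generated by $\{gB\,|\,g\in\G\}$ is a density basis iff $\G$ has a block conformal subgroup of finite index.
\end{TheoC}

Thus every such density basis is controlled by the strong maximal function in suitable coordinates. Finally, dilation invariance cannot be removed from Theorem A. In Paragraph \ref{PDil} we give a translation invariant family of parallelograms whose maximal operator is bounded on $L_2(\R^2)$ and unbounded on $L_p(\R^2)$ for $p<3/2$.

\section{A localization principle}\label{S1}

The analytic input for Theorem A extends the localization principle of \cite{PR2} from segments to shapes. Coordinate axes are replaced by subspaces on which all the seminorms are nearly proportional. We write $p'=p/(p-1)$.

\subsection{Frames and cells}

Let $K\ge1$. A \emph{$K$-frame} for $\E$ consists of a direct sum $V_0\oplus V_1\oplus\cdots\oplus V_m\subset\R^n$ with $m\ge0$ and, for each $j\ge1$, a Euclidean norm $\|\cdot\|$ on $V_j\ne0$ and a function $a_j:\E\to(0,\infty)$. We require that, for every $E\in\E$, the seminorm $|\cdot|_E$ vanishes on $V_0$ and
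\begin{equation}\label{frame}
K^{-1}a_j(E)\|v\|\,\le\,|v|_E\,\le\,Ka_j(E)\|v\|\qquad(v\in V_j,\ j\ge1).
\end{equation}
The norms need not be the ambient one. The \emph{dimension} of the frame is that of the direct sum, and the frame is \emph{complete} if its dimension is $n$. Its \emph{cells} are the families
$$\big\{E\in\E\ \big|\ \rho\le a_j(E)/a_k(E)\le2\rho\big\},\qquad1\le j\ne k\le m,\quad\rho>0.$$
A frame for $\E$ restricts to a frame for any subfamily.

\subsection{Reduction to cells}

The proof below uses the signed partition of unity from \cite{PR2} and the bootstrap of \cite{NSW}, in the form due to Christ which appears in \cite{C}.

\begin{lemma}\label{Loc}
Let $\E$ be a finite family with a complete $K$-frame and let $1<p\le2$. Then
$$\|M_\E\|_p\le(p')^{C(n,K)}\max\Big\{1,\ \sup_{\mathcal C\ \mathrm{cell}}\|M_{\mathcal C}\|_p\Big\}.$$
\end{lemma}

\begin{proof}
Constants depend only on $n$ and $K$. Since $p'\ge2$, they can be absorbed in powers of $p'$. Let $\beta$ be the maximum on the right. The case $m=0$ is trivial.

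By John's theorem, applied in the span of each shape, we may assume that $Q_E(\xi)=|\xi|_E^2$ is a quadratic form. Let $G_{E,r}$ be the Gaussian average with symbol $\exp(-r^2Q_E)$. Then $\sup_rG_{E,r}|f|$ is pointwise comparable to $M_{\{E\}}f$. After a linear change of variables the $V_j$ are blocks of coordinates with their standard norms, and we write $\xi=(\xi_0,\ldots,\xi_m)$. We also round each $a_j$ down to a power of $2$. Each family $\{a_j/a_k=2^i\}$ is then covered by two of the original cells. These changes only enlarge $K$ by a dimensional factor.

Put $R=2nK^2$ and fix $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/R,R]$. Let $\Sigma$ be the set of pairs $\sigma=(j,k)$ with $1\le j<k\le m$, and let $P_{\sigma,i}$ be the multiplier with symbol $\psi(2^i|\xi_j|/|\xi_k|)$. For $\Gamma\subset\Sigma$ and $\mathbf i\in\Z^\Gamma$ define
$$P_{\mathbf i}=\prod_{\sigma\in\Gamma}P_{\sigma,i_\sigma},\qquad S_\Gamma f=\Big(\sum_{\mathbf i\in\Z^\Gamma}|P_{\mathbf i}f|^2\Big)^{1/2},$$
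so that $S_\emptyset f=|f|$. Products of the symbols $\sum_i\pm\psi(2^i|\xi_j|/|\xi_k|)$ satisfy the Marcinkiewicz condition, uniformly in the signs: their derivatives of order $\alpha\in\{0,1\}^n$ are $O(|\xi^\alpha|^{-1})$. Their $L_p$ multiplier norms are therefore $O((p')^{6n})$, see \cite[Section 6.2]{Gr}. Khintchine's inequality in each index gives
\begin{equation}\label{LP}
\|S_\Gamma f\|_p\le(p')^C\|f\|_p.
\end{equation}

Write $a_j(E)/a_k(E)=2^{i_\sigma(E)}$ and set
$$T_E=\prod_{\sigma\in\Sigma}\big(1-P_{\sigma,i_\sigma(E)}\big),\qquad D_E(\xi)=\sum_{j\ge1}a_j(E)^2|\xi_j|^2.$$
We have $Q_E\le nK^2D_E$ everywhere. Where the symbol of $T_E$ is nonzero, the largest of the numbers $a_j(E)|\xi_j|$, call it $b$, exceeds $R$ times each of the others. There \eqref{frame} gives $|\xi|_E\ge b/K-nKb/R=b/(2K)$. Hence $Q_E\ge cD_E$ on that set, with $c=1/(4nK^2)$.

Choose a smooth function $\chi$ which vanishes on $[0,c/2]$ and equals $1$ on $[c,\infty)$. The symbol
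$$\exp(-r^2Q_E)\ \chi\Big(\frac{1+r^2Q_E}{1+r^2D_E}\Big)$$
agrees with that of $G_{E,r}$ wherever the symbol of $T_E$ is nonzero. In the variables $ra_j(E)\xi_j$, $j\ge1$, these symbols form a bounded subset of the Schwartz class. Indeed, the rescaled quadratic forms have bounded coefficients, and the cutoff forces Gaussian decay. It follows that $|G_{E,r}T_Ef|\le CM_*(T_Ef)$, where $M_*$ is the composition of the $n$ one-dimensional Hardy--Littlewood operators.

For $\mathbf i\in\Z^\Gamma$, let $\E_{\mathbf i}$ consist of the shapes with $i_\sigma(E)=i_\sigma$ for all $\sigma\in\Gamma$. Expanding $T_E$ and $1-T_E$, we find for $f\ge0$ that
\begin{equation}\label{expand}
M_\E f\le C\sum_\Gamma M_*S_\Gamma f+C\sum_{\Gamma\ne\emptyset}\ \sup_{\mathbf i\in\Z^\Gamma}M_{\E_{\mathbf i}}P_{\mathbf i}f.
\end{equation}
Fix $\Gamma\ne\emptyset$, so that $\|M_{\E_{\mathbf i}}\|_p\le C\beta$. Put $S=S_\Gamma f$ and $h_{\mathbf i}=|P_{\mathbf i}f|^{2/p}S^{1-2/p}$, with $h_{\mathbf i}=0$ where $S=0$. Then $|P_{\mathbf i}f|=h_{\mathbf i}^{p/2}S^{1-p/2}$ and $\sum_{\mathbf i}h_{\mathbf i}^p=S^p$. Two applications of H\"older's inequality yield
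\begin{align*}
\Big\|\sup_{\mathbf i}M_{\E_{\mathbf i}}P_{\mathbf i}f\Big\|_p&\le\Big(\sum_{\mathbf i}\|M_{\E_{\mathbf i}}h_{\mathbf i}\|_p^p\Big)^{1/2}\|M_\E S\|_p^{1-p/2}\\
&\le C\beta^{p/2}\|M_\E\|_p^{1-p/2}\|S\|_p.
\end{align*}
By \eqref{LP} and \eqref{expand}, $\|M_\E\|_p\le A+A\beta^{p/2}\|M_\E\|_p^{1-p/2}$ with $A=(p')^C$. The norm is finite because $\E$ is finite, and so it is at most $4A^2\beta$.
\end{proof}

\begin{remark}
Blocks of dimension larger than one produce good families with no directional analogue. The unit disc of the hyperplane $(1,a)^\perp$, with $a\in\R^{n-1}$ and $0<|a|\le1$, has seminorm comparable to $|\xi'-\xi_1a|$. The subspaces $\{\xi_1=0\}$ and $\{\xi'=0\}$ form a frame, with functions $1$ and $|a|$. Thus any sequence of normals with $|a^{(j)}|=2^{-j}$ gives a bounded maximal operator, however the vectors $a^{(j)}/|a^{(j)}|$ are distributed.
\end{remark}

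\section{Convex bases vs Kakeya trees}

This section contains the proof of Theorem A. We first construct frames in the absence of Kakeya trees, and then construct Kakeya type sets in their presence.

\subsection{A Gram--Schmidt process for families of seminorms}

Fix $1<p\le2$ and a finite family $\E$ with no Kakeya tree of height $N$ and precision $\eps$. We may assume $\eps\le1$. Define the \emph{size} of $X\subset\E$ by
$$s(X)=\frac{\log\max\{1,\|M_X\|_p\}}{\log p'},\qquad s(\emptyset)=0.$$
Size is monotone, and the triangle inequality gives
\begin{equation}\label{union}
s(X_1\cup\cdots\cup X_D)\le\max_is(X_i)+\log_2D.
\end{equation}
The \emph{gap} of a frame for $X$ is $s(X)$ minus the largest size of a cell, the latter being $0$ if there are no cells. Lemma \ref{Loc} says that a complete $K$-frame has gap at most $C(n,K)$. The next lemma shows that an incomplete frame with a large gap can always be extended.

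\begin{lemma}\label{GS}
For each $K\ge1$ there are $K',C\ge1$, depending only on $n,K,\eps$, with the following property. Let $g\ge1$, and let $X\subset\E$ have a $K$-frame of dimension $\nu<n$ with gap at least $CNg$. Then some subfamily of $X$ has a $K'$-frame of dimension $\nu+1$ with gap at least $g$.
\end{lemma}

\begin{proof}
Let $s_0$ be the largest size of a cell of the given frame, and put
$$\delta=\frac\eps{4n},\qquad\theta=\frac\delta{16K^2},\qquad K'=\frac{4K}\theta.$$
Two coverings will appear below, each with a number of pieces bounded in terms of $n,K,\eps$. Fix $c\ge2$ so that $2^c$ bounds both numbers, and set $b=g+3c$.

\smallskip
\noindent\emph{Step 1. Pruning.} Let $T$ be the union of $\delta K^{-2}$-nets in the unit spheres of $V_1,\ldots,V_m$, with $\#T$ bounded in terms of $n,K,\eps$. By \eqref{frame}, for each unit vector $d\in V_j$ there is $t\in T$ such that
\begin{equation}\label{net}
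|d-t|_E\le\delta|t|_E\qquad\text{for all }E\in X.
\end{equation}
Say that $Y_0,Y_1\subset X$ are \emph{$t$-separated} if there is $\xi$ with $|\xi|_E<\eps|t|_E$ on $Y_0$ and $|\xi-t|_E<\eps|t|_E$ on $Y_1$. For nonempty $Y$, let $h_t(Y)\in[0,N-1]$ be the largest height of a Kakeya tree in $Y$ with vector $t$ and precision $\eps$. If $Y_0,Y_1\subset Y$ are nonempty and $t$-separated, joining two trees gives
$$h_t(Y)\ge1+\min\{h_t(Y_0),h_t(Y_1)\}.$$

Start with $Y=X$. Suppose that, for some $t\in T$, the family $Y$ contains two nonempty $t$-separated subfamilies, each of size at least $s(Y)-b$. Replace $Y$ by one on which $h_t$ is smallest, and repeat. Each step lowers $\sum_{t\in T}h_t(Y)$, so there are at most $N\#T$ steps. The final family $Y$ has size $S\ge s(X)-bN\#T$ and satisfies
\begin{itemize}
\item[$(*)$] No two subfamilies of $Y$ of size at least $S-b$ are $t$-separated with $t\in T$.
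\end{itemize}
Here we have chosen $C$ so large that
\begin{equation}\label{room}
S>s_0+2b,
\end{equation}
which is possible because $b\le4cg$. In particular, a family of size at least $S-b$ is nonempty and is not contained in a cell.

\smallskip
\noindent\emph{Step 2. Compatibility of corrections.} Fix $\ell\notin V_0\oplus\cdots\oplus V_m$. Given $j\ge1$, call a pair $(z,r)\in V_j\times(0,\infty)$ \emph{marked} if there is $w=w_1+\cdots+w_m$, with $w_k\in V_k$ and $w_j=z$, such that
\begin{equation}\label{marked}
\big\{E\in Y\ \big|\ |\ell-w|_E\le\delta K^{-1}r\,a_j(E)\big\}\quad\text{has size at least }S-g-2c.
\end{equation}
We claim that two marked pairs with the same $j$ satisfy
\begin{equation}\label{helly}
\|z-z'\|\le\max\{r,r'\}.
\end{equation}

Assume not. Let $w,w'$ and $Z,Z'$ be the corresponding vectors and families in \eqref{marked}. Put $d_k=w_k'-w_k$ and $J=\{k\,|\,d_k\ne0\}$. Then $j\in J$, and by \eqref{frame},
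$$|\ell-w|_E\le\delta|d_j|_E\ \text{ on }Z,\qquad|\ell-w'|_E\le\delta|d_j|_E\ \text{ on }Z'.$$
For distinct $k,l\in J$, the condition $\delta\le|d_k|_E/|d_l|_E\le1/\delta$ confines $a_k(E)/a_l(E)$ to an interval whose endpoints have ratio $K^4/\delta^2$. The shapes satisfying one of these conditions are therefore covered by boundedly many cells. Divide the other shapes into at most $n!$ classes, according to the order of the numbers $|d_k|_E$, $k\in J$. This is the first covering.

By \eqref{union}, one piece of $Z$ has size at least $S-b$, and by \eqref{room} it is not contained in a cell. Replace $Z$ by this piece, and do the same with $Z'$. On each of the two families, the numbers $|d_k|_E$ now have a fixed order, and each is at most $\delta$ times the next. The two orders may differ.

Let $A$ be the set of $k\in J$ with $|d_k|_E\ge|d_j|_E$ on $Z$, so that $j\in A$. Let $l$ be the element of $A$ for which $|d_l|_E$ is largest on $Z'$. Consider
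$$\xi\,=\,\ell-w-\sum_{k\in J\setminus A}d_k\,=\,\ell-w'+\sum_{k\in A}d_k.$$
The first expression gives $|\xi|_E\le n\delta|d_j|_E\le n\delta|d_l|_E$ on $Z$. The second gives $|\xi-d_l|_E\le n\delta|d_l|_E$ on $Z'$. Divide by $\|d_l\|$ and approximate $d_l/\|d_l\|$ by $t\in T$ as in \eqref{net}. Since $(2n+1)\delta<\eps$, the families $Z$ and $Z'$ are $t$-separated. This contradicts $(*)$ and proves \eqref{helly}.

Consequently, for each $j\ge1$ there is $z_j\in V_j$ such that
\begin{equation}\label{centre}
\|z_j-z\|\le2r\qquad\text{for every marked pair }(z,r)\text{ with index }j.
\end{equation}
If no pair is marked, take $z_j=0$. If the marked radii have infimum $r_0>0$, take the first entry of a marked pair with $r<2r_0$. If $r_0=0$, take the limit of the first entries along a sequence with $r\to0$, which exists by \eqref{helly}.

\smallskip
\noindent\emph{Step 3. Extension of the frame.} Set $v=\ell-z_1-\cdots-z_m$. If $\{E\in Y\,|\,|v|_E=0\}$ has size at least $S-1$, we restrict to this family and add $v$ to $V_0$. By \eqref{room} the gap is at least $g$.

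Otherwise $Y^+=\{E\in Y\,|\,|v|_E>0\}$ has size at least $S-1$. On $Y^+$ we add the block $V_{m+1}=\R v$, with $\|v\|=1$ and $a_{m+1}(E)=|v|_E$. If this frame has gap at least $g$ we are done. If not, one of its cells has size at least $S-g-1$. By \eqref{room} this cell is new, so it has the form
$$Z=\big\{E\in Y^+\ \big|\ \rho\,a_j(E)\le|v|_E\le2\rho\,a_j(E)\big\}$$
with $1\le j\le m$. Let $Z_1$ consist of those $E\in Z$ such that $|v-z|_E\ge\theta\rho\,a_j(E)$ for all $z\in V_j$. We show that $s(Z\setminus Z_1)<S-g-2$.

Suppose the contrary. For each $E\in Z\setminus Z_1$ there is $z\in V_j$ with $|v-z|_E<\theta\rho\,a_j(E)$, and \eqref{frame} places $z$ in the annulus
$$\rho/(2K)\le\|z\|\le3K\rho.$$
A $\theta\rho/K$-net of this annulus gives the second covering. By \eqref{union}, there is a single $z$ in the annulus such that $|v-z|_E\le2\theta\rho\,a_j(E)$ on a family of size at least $S-g-2c$. Hence $(z_j+z,r)$ is marked for $r=2\theta\rho K/\delta=\rho/(8K)$. Now \eqref{centre} gives $\|z\|\le\rho/(4K)$, a contradiction.

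It follows from \eqref{union} that $s(Z_1)\ge S-g-2$. For $E\in Z_1$, $z\in V_j$ and $\alpha\in\R$ we have
$$\max\Big\{\theta|\alpha|,\ \frac{\|z\|}K-2|\alpha|\Big\}\le\frac{|z+\alpha v/\rho|_E}{a_j(E)}\le K\|z\|+2|\alpha|.$$
Replace $V_j$ by $V_j\oplus\R v$, declaring $v/\rho$ to be a unit vector orthogonal to $V_j$, and keep the functions $a_1,\ldots,a_m$. This is a $K'$-frame for $Z_1$ of dimension $\nu+1$. Its gap is at least $S-g-2-s_0\ge g$.
\end{proof}

\begin{proof}[Proof of a) in Theorem A]
We may assume that $\E$ is finite. Put $K_0=1$, and let $K_{\nu+1}$ and $C_\nu$ be the constants given by Lemma \ref{GS} for $K=K_\nu$. Let $g_n=C(n,K_n)+1$, with the constant of Lemma \ref{Loc}, and $g_\nu=C_\nu Ng_{\nu+1}$ for $\nu<n$. The frame of dimension $0$ has gap $s(\E)$. If $s(\E)\ge g_0$, then $n$ applications of Lemma \ref{GS} produce a complete $K_n$-frame with gap at least $g_n$, contrary to Lemma \ref{Loc}. Thus $s(\E)<g_0=C(n,\eps)N^n$.
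\end{proof}

\subsection{Kakeya trees produce Kakeya sets}

We attach a random system of stripes to each vertex of the tree. The resulting percolation is critical, and its variance depends on $\langle t,x\rangle$.

\begin{lemma}\label{Kak}
Let $\E$ consist of the shapes of a Kakeya tree of height $N$ and precision $\eps=N^{-2}$, with $N$ larger than an absolute constant. Then there is a bounded measurable set $F$ such that
$$\big|\{M_\E\chi_F\ge4^{-n}\}\big|\,>\,c_n\log N\,|F|.$$
\end{lemma}

\begin{proof}
Dilate the shapes so that $|t|_{E_\eta}=1$. Let $\theta_u$ be independent and uniformly distributed in $[0,2]$. Define
$$y_{\eta,k}(x)=\langle\xi_u-\eta_kt,x\rangle+\theta_u,\qquad u=\eta_1\cdots\eta_{k-1}.$$
Let $S_\eta$ be the set of $x$ such that $\lfloor y_{\eta,k}(x)\rfloor\equiv\eta_k\pmod2$ for all $1\le k\le N$, and put $S=\bigcup_\eta S_\eta$.

Fix $x$ with $\tau=\langle t,x\rangle\in[0,1]$. Declare an edge of the binary tree open when its parity condition holds. Then $x\in S$ iff an open path joins the root to a leaf. At a vertex $u$, the variable $\langle\xi_u,x\rangle+\theta_u$ is uniform modulo $2$. The left edge is open when it lies in $[0,1)$, and the right edge when it lies in $[1+\tau,2+\tau)$. So each edge is open with probability $1/2$, and both are open with probability $\tau/2$. Different vertices are independent. The probability $q_k$ of crossing $k$ levels therefore satisfies $q_0=1$ and $q_{k+1}=q_k-\tau q_k^2/2$. This gives $\tau/2\le q_{k+1}^{-1}-q_k^{-1}\le\tau$, and hence
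\begin{equation}\label{perc}
\frac1{1+N\tau}\le\mathbb P(x\in S)\le\frac1{1+N\tau/2}.
\end{equation}

Let $S_\eta^\circ$ be the part of $S_\eta$ where every $y_{\eta,k}$ is at distance at least $\eps$ from $\Z$, and put $S^\circ=\bigcup_\eta S_\eta^\circ$. The definition of a Kakeya tree gives $S_\eta^\circ+E_\eta\subset S_\eta$. Also $\mathbb P(x\in S_\eta\setminus S_\eta^\circ)\le2^{-N}\cdot2N\eps$, so that $\mathbb P(x\in S\setminus S^\circ)\le2/N$.

Let $Z(I,R)$ be the cylinder of points with $\langle t,x\rangle\in I$ and distance at most $R$ from $\R t$. Choose $R$ so that all the $E_\eta$ lie in the ball of radius $R$, and set
$$F=S\cap Z([\tfrac14,1],2R),\qquad H=S^\circ\cap Z([0,\tfrac12],R).$$
If $x\in H\cap S_\eta^\circ$, then $x+y/2\in F$ for every $y\in E_\eta$ with $\langle t,y\rangle\ge1/2$. These $y$ include $\frac34y_0+\frac14E_\eta$, where $y_0\in E_\eta$ satisfies $\langle t,y_0\rangle=1$. Thus $M_\E\chi_F\ge4^{-n}$ on $H$. With $V=|Z([0,1],R)|$, integration of \eqref{perc} gives
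$$\mathbb E|F|\le\frac{2^{n+2}V}N,\qquad\mathbb E|H|\ge\frac VN\Big(\log\big(1+\tfrac N2\big)-1\Big).$$
Therefore $|H|>c_n\log N\,|F|$ for some choice of the $\theta_u$.
\end{proof}

\subsection{Differentiation of integrals}

\begin{proof}[End of the proof of Theorem A]
Assertion b) follows from Lemma \ref{Kak} for large $N$ and is trivial for bounded $N$.

Let $\E$ be the family of shapes of $\B$. If $x\in B$ and $E=\overline{B-B}$, then $B\subset x+E$. By John's theorem, $E$ lies in a translate of $3nB$. Hence $M_\B$ and $M_\E$ are pointwise comparable, with constants depending only on $n$. The averages defining $M_\E f$ are continuous in $x$, so the supremum may be taken over countably many of them. By monotone convergence, bounds for finite subfamilies pass to $M_\B$.

Assume iv). Then a) gives $\|M_\B\|_p\le C(p-1)^{-k}$ for $1<p\le2$ and some $k$, and interpolation with $L_\infty$ gives iii). Yano's theorem \cite{Y} states that a sublinear operator with this growth maps $L\log^kL$ boundedly into $L_1$ on sets of finite measure. Since continuous functions are dense in $L\log^kL$ on a cube, ii) follows. Each of ii) and iii) implies i), the latter by the same density argument.

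Finally, the Busemann--Feller theorem \cite{BF}, \cite[Chapter III]{dG} states that a density basis invariant under translations and dilations satisfies
$$|\{M_\B\chi_F>\lambda\}|\le C_\lambda|F|$$
for every $0<\lambda<1$ and every bounded measurable set $F$. By Lemma \ref{Kak} this excludes Kakeya trees, so i) implies iv).
\end{proof}

\section{Shadows, orbits, and the role of dilations}

\subsection{A Kakeya tree with no Kakeya shadows}

Fix a small absolute constant $r>0$ and put $r_k=r^{10^k}$, so that $r_{k+1}=r_k^{10}$. Let $\mathrm C$ be the Cantor set of sums $\sum_{k\ge1}\epsilon_kr_k$ with \emph{digits} $\epsilon_k\in\{0,1\}$. If $j\ge2$ has binary expansion $1\eta_1\cdots\eta_N$, define
$$x_j=2^{-j},\qquad s_j=\sum_{k=1}^N\eta_kr_{N+k},\qquad\omega_j=\big(1,\ x_j,\ s_j+s_j^2x_j\big).$$
Let $\Omega$ be the set of directions of the $\omega_j$. Note that $s_j\in\mathrm C$ and $s_j\le2r_{N+1}\le x_j^2$. With $\ell_a=(-a,-a^2,1)$ we have
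\begin{equation}\label{conic}
\langle\ell_a,\omega_j\rangle=(s_j-a)\big(1+(s_j+a)x_j\big).
\end{equation}
In the projective plane, $\omega_j$ lies on the line $\ell_{s_j}^\perp$, and these lines are tangent to a conic. The splitting at a vertex is visible only from points very close to the corresponding line. The point of the construction is that no three of the lines are concurrent.

\begin{proof}[Proof of Theorem B]
Take $t=(1,0,0)$. For $u=\eta_1\cdots\eta_{k-1}$, set $\xi_u=\ell_a/r_{N+k}$ with $a=\sum_{i<k}\eta_ir_{N+i}$. If $j$ has expansion $1\eta_1\cdots\eta_N$, then $\langle t,\omega_j\rangle=1$ and \eqref{conic} gives $\langle\xi_u,\omega_j\rangle=\eta_k+O(r_{N+1})$. This is a Kakeya tree of height $N$ and precision $O(r_{N+1})$. By Theorem A, $\|M_\Omega\|_p=\infty$ for all $p<\infty$.

For the shadows it suffices to treat $1<p\le2$. Let $\Pi=P^\perp$ with $|P|=1$. For a set $J$ of indices, let $m(J)$ be the $L_p(\Pi)$ norm of the maximal operator of the projections of $\omega_j$, $j\in J$. Suppose that $\phi,\phi'$ are independent linear forms which vanish at $P$ and at none of these $\omega_j$. They define a complete $1$-frame in $\Pi$, so Lemma \ref{Loc} gives
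\begin{equation}\label{planar}
m(J)\le C_p\max\Big\{1,\ \sup_{\rho>0}m\big(\{j\in J\ |\ \rho\le|\phi(\omega_j)/\phi'(\omega_j)|\le2\rho\}\big)\Big\}.
\end{equation}
All constants below are independent of $P$. Put $Q(a)=\langle\ell_a,P\rangle$. This is a polynomial of degree at most two whose coefficients form a unit vector.

\smallskip
\noindent\emph{Claim.} If the numbers $s_j$, $j\in J$, share their first $k\ge1$ digits and satisfy $|Q(s_j)|\ge r_k^3$, then $m(J)\le C_p$.

\smallskip
Let $a$ be their common truncation to $k$ digits. Then
$$0\le s_j-a\le\min\{x_j^2,2r_{k+1}\}\le2x_jr_k^5,\qquad|Q(a)|\ge r_k^3/2.$$
Let $L\omega=\omega-\langle\ell_a,\omega\rangle P/Q(a)$ be the projection onto $\ell_a^\perp$ along $P$. By \eqref{conic}, $|L\omega_j-\omega_j|\le8r_k^2x_j\le x_j/10$. Let $\phi'$ and $\phi$ be the first and second coordinates of $L$. These forms are independent and vanish at $P$, and $\phi(\omega_j)/\phi'(\omega_j)\in[x_j/2,2x_j]$. Each cell in \eqref{planar} has at most four indices, which proves the Claim.

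\smallskip
Divide $[0,1]$ into at most four closed intervals on which $|Q|$ is monotone. It suffices to consider the indices with $s_j$ in one such interval $I$. Let $\alpha$ minimize $|Q|$ on $I\cap\mathrm C$. For $s\in I\cap\mathrm C$ we have $|Q|\le|Q(s)|$ between $\alpha$ and $s$. Lagrange interpolation at $\alpha$, $s$ and their midpoint gives $|Q(s)|\ge c|s-\alpha|^2$ with $c$ absolute.

Let $J_k$ consist of the indices for which $s_j$ first differs from $\alpha$ in the $k$-th digit. On $J_k$ we have $r_k/2\le|s_j-\alpha|\le2r_k$. Since $r$ is small, the Claim gives $m(J_k)\le C_p$. Let $\kappa\in\{0,1,\ldots,\infty\}$ be the number of $k\ge1$ with $|Q(\alpha)|<r_k^3$.

Consider first the indices for which $s_j$ and $\alpha$ share their first $\kappa$ digits. If $\kappa<\infty$, they satisfy $|Q(s_j)|\ge|Q(\alpha)|\ge r_{\kappa+1}^3$. We split them according to the next digit and apply the Claim twice. If $\kappa=\infty$, then $P$ and these $\omega_j$ lie in the plane $\ell_\alpha^\perp$, so they project to at most one direction.

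It remains to bound $m(\bigcup_{k\le\kappa}J_k)$ when $\kappa\ge1$. Let
$$\phi(\omega)=\langle\ell_\alpha-Q(\alpha)P,\omega\rangle,\qquad\phi'(\omega)=\langle(A,B,0),\omega\rangle,$$
where $\max\{|A|,|B|\}=1$ and $\phi'(P)=0$. Both forms vanish at $P$. They are independent because the last coefficient of $\phi$ is nonzero. By \eqref{conic},
$$r_k/4\le|\phi(\omega_j)|\le4r_k\qquad(j\in J_k,\ k\le\kappa).$$
The intervals $(3x_j/4,5x_j/4)$ are disjoint, so $x_j/4\le|A+Bx_j|\le2$ for all but at most one $j$. Set that index aside. If $\alpha\ne0$, also set aside $J_{k_0}$, where $k_0$ is the position of the first nonzero digit of $\alpha$. Both contribute at most $C_p$.

For every remaining $j\in J_k$, one of the first $k$ digits of $s_j$ is nonzero. Thus $x_j^2\ge s_j\ge r_k$, and
$$r_k/8\le|\phi(\omega_j)/\phi'(\omega_j)|\le16r_k^{1/2}.$$
Since $32r_{k+1}^{1/2}=32r_k^5<r_k/8$, each cell in \eqref{planar} meets at most one $J_k$. This proves the uniform bound for the shadows.

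If $\Omega$ admitted Kakeya shadows, Fubini's theorem would give $\int_RM_{\Omega_\Pi}\chi_F\ge|R|/(4c_0)$ for each rectangle in the definition. By disjointness, $\|M_{\Omega_\Pi}\chi_F\|_2^2\ge m|F|/(16c_0^3)$, which is impossible for large $m$. Finally, HD-lacunary sets of finite order have bounded maximal operators \cite{PR2}, so $\Omega$ is not a finite union of them.
\end{proof}

\subsection{Orbits of linear groups}

The definition of a Kakeya tree involves only seminorms. Admitting Kakeya trees is unaffected if we multiply each seminorm by a positive constant or pass to uniformly equivalent ones. Since the defining inequalities are strict, a tree formed by limits of seminorms of a family also yields a tree in that family.

\begin{lemma}\label{metric}
Let $W,U$ be Euclidean spaces of dimension at most $n$, and let $\Lambda\subset\operatorname{Hom}(U,W)$, with the Hilbert--Schmidt metric. The following families of seminorms on $W\oplus U$, indexed by $c\in\Lambda$, admit Kakeya trees:
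\begin{itemize}
\item[a)] $|(w,q)|_c=|w+cq|$, if $\Lambda$ is nonempty and has no isolated points,
\item[b)] $|(w,q)|_c=|w+cq|+|q|$, if $\Lambda$ is an unbounded orbit of a group of isometries.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\delta>0$. We can index points of $\Lambda$ by the leaves of an arbitrarily tall binary tree so that the following holds. The two clusters below each vertex $u$ are at distance $D_u>0$ and have diameter at most $\delta D_u$, and in case b) also $D_u\ge1/\delta$. In case a), repeatedly replace each leaf by two very close points. In case b), repeatedly join the configuration to a distant isometric copy.

At a vertex $u$, pick $c_0,c_1$ in the two clusters. Choose $q$ with $|q|\le\sqrt n/D_u$ such that $t_u=(c_1-c_0)q$ is a unit vector, and put $\xi_u=(-c_0q,q)$. Then $|\xi_u|_c\le2\sqrt n\,\delta$ on the first cluster and $|\xi_u-(t_u,0)|_c\le2\sqrt n\,\delta$ on the second.

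Colour $u$ by a nearest point to $t_u$ in a fixed $\delta$-net of the unit sphere of $W$. For each colour, consider the largest height of an embedded binary tree whose branching vertices all have that colour. The sum of these heights is at least the height of the whole tree. This follows by induction, passing to the subtree in which the colour of the root has the smaller height. So some colour $t$ occurs with arbitrarily large height. It gives Kakeya trees with vector $(t,0)$ and precision $4\sqrt n\,\delta$.
\end{proof}

\begin{proof}[Proof of Corollary C]
If $\G$ has a block conformal subgroup of finite index, the sets $gB$ are uniformly comparable to products of balls. The maximal operator is then dominated by a composition of Hardy--Littlewood operators.

For the converse, the seminorm of $gB$ is comparable to $|g^{\mathrm t}\xi|$, and being block conformal is preserved by transposition. By Theorem A it suffices to prove the following. If $\G\subset GL(V)$ and the norms $|g\,\cdot|$, $g\in\G$, do not admit Kakeya trees, then a subgroup of finite index is block conformal. We argue by induction on $\dim V$.

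Let $\mathcal S$ be the closure of $\R_+\G$ in $\operatorname{End}(V)$. Let $\mathcal S_0$ consist of its elements of norm one whose rank is minimal among the nonzero elements of $\mathcal S$. This set is compact, so $|A\xi|\sim\operatorname{dist}(\xi,\ker A)$ uniformly for $A\in\mathcal S_0$. The kernels form a compact $\G$-invariant subset of a Grassmannian. In a local chart they are graphs $\{w=-cq\}$, and the distance to such a graph is comparable to $|w+cq|$. By Lemma \ref{metric} a), the set of kernels has no nonempty perfect subset. It is therefore countable, and its last nonempty Cantor--Bendixson derivative is finite and invariant.

Passing to a subgroup of finite index, we may assume that $\G$ preserves $W=\ker A$ for some $A\in\mathcal S_0$. Since $Ag/\|Ag\|\in\mathcal S_0$ also has kernel $W$,
$$\operatorname{dist}(g\xi,W)\sim|Ag\xi|\sim\|Ag\|\operatorname{dist}(\xi,W).$$
Thus the action on $V/W$ is bounded modulo scalars. It is an action by similarities for a suitable Euclidean norm, with ratio $\chi(g)$. By induction, after passing to finite index again, $W=\bigoplus_jW_j$ and $\G$ acts on $W_j$ by similarities with ratio $\chi_j(g)$.

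We must find an invariant complement of $W$. The complements form a product of affine spaces $\mathcal A_j$ modelled on $\operatorname{Hom}(V/W,W_j)$, and $\G$ acts on $\mathcal A_j$ by similarities with ratio $\chi_j/\chi$.

We first observe that a subgroup $\mathrm H$ on which all the $\chi_j$ equal $\chi$ fixes a complement. Otherwise it acts by isometries with unbounded orbits. Fix a complement $U\simeq V/W$ and write $h^{-1}U=\{(-c_hq,q)\}$. Then $|h(w,q)|\sim\chi(h)\big(|w+c_hq|+|q|\big)$, and Lemma \ref{metric} b) gives Kakeya trees.

The observation applies to the commutator subgroup of $\G$. Its fixed points in $\mathcal A_j$ form a nonempty affine subspace, on which $\G$ acts by commuting maps. If $\chi_j\ne\chi$, one of these maps is a strict contraction, and its unique fixed point is fixed by $\G$. Together these fixed points determine an invariant subspace $V'$ with $V'+W=V$ and $V'\cap W=\bigoplus_{\chi_j=\chi}W_j$. Applying the observation to the action of $\G$ on $V'$ gives the required complement.
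\end{proof}

\subsection{Bases without dilation invariance}\label{PDil}

Put $L_j=2^{-j^2}$ and consider the parallelograms
$$B_j=\big\{\alpha(1,j)+\beta(0,1)\ \big|\ |\alpha|<L_j,\ |\beta|<L_{2j}/j\big\},\qquad j\ge1.$$

\begin{proposition}
Let $\B$ consist of all translates of the $B_j$. Then $M_\B$ is bounded on $L_2(\R^2)$, and it is not of weak type $(p,p)$ for any $p<3/2$.
\end{proposition}

\begin{proof}
Take $\phi\in C_c^\infty(-1,1)$ with positive inverse Fourier transform, and let $T_j$ have symbol $\phi(L_j(\xi_1+j\xi_2))$. Then $M_\B f\le C\sup_jT_jM_2f$, where $M_2$ is the vertical Hardy--Littlewood operator. Let $\chi\in C_c^\infty(\R^2)$ equal $1$ on the unit ball. The parts of the $T_j$ cut off by $\chi(jL_j\xi)$ are uniformly dominated by the Hardy--Littlewood operator. On the support of the remaining part there are two possibilities. Either $|\xi_2|>2/L_j$, and then $j$ is the integer nearest to $-\xi_1/\xi_2$, or else $1/(jL_j)\le|\xi|\le5j/L_j$. These supports have bounded overlap, and Plancherel's theorem gives the $L_2$ bound.

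Now let $Q$ be a large integer and $h=L_{2Q}$. Write $[\![\,\cdot\,]\!]$ for the distance to $\Z$, and define the periodic sets
$$F=\big\{[\![x/h]\!]\le Q^{-2},\ [\![y/h]\!]\le4/Q\big\},\qquad H_j=\big\{[\![(y-jx)/h]\!]\le1/Q\big\}$$
for $Q<j\le2Q$. If $(x,y)\in H_j$, every point $(x',y')\in(x,y)+B_j$ with $[\![x'/h]\!]\le Q^{-2}$ belongs to $F$. Since $L_j\ge h$, we get $M_\B\chi_F\ge cQ^{-2}$ on $H_j$. On the period square the $H_j$ are pairwise independent events of probability $2/Q$, so their union has density at least $1/2$ by the Cauchy--Schwarz inequality. The density of $F$ is $16Q^{-3}$. Truncating to a large square, weak type $(p,p)$ forces $1\le CQ^{2p-3}$ for all large $Q$, and hence $p\ge3/2$.
\end{proof}

\end{document}
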